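\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\CI}{\mathcal C}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\title{A Cohen--Lenstra law for Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting distribution of a non-Eisenstein Hecke algebra when the level is raised at many random primes. A reduced complete intersection occurs with probability inversely proportional to its discriminant and to its number of automorphisms.
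\end{abstract}

\tableofcontents

\section{Introduction}

The congruences between the newforms of a given level which lift a fixed mod $p$ Galois representation are recorded by a local Hecke algebra. Under standard hypotheses the Taylor--Wiles method shows that this ring is a complete intersection. It does not tell us which complete intersection to expect. We answer this question for levels with many prime factors. Our main result, Theorem \ref{main}, gives the limiting frequency of every isomorphism class. The proof is unconditional.

\subsection{Notation}

Let $p\geq 7$ be a prime and let $k$ be a finite field of characteristic $p$ with $\kappa$ elements. Put $W=W(k)\subset\overline{\Z}_p$ and
\[c=\prod_{i\geq1}(1-\kappa^{-i}).\]
A \emph{ring} will mean a complete Noetherian local $W$-algebra with residue field $k$. Its maximal ideal is written $\m_R$, or simply $\m$, and $e(R)=\dim_k\m/(\m^2,p)$. The symbols $\Sur$ and $\Aut$ refer to $W$-algebra homomorphisms. We put $P_g=W[[x_1,\ldots,x_g]]$.

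We write $G_F$ for the absolute Galois group of a field $F$, $G_\ell\subset G_\Q$ for a decomposition group, and $\varepsilon$ for the $p$-adic cyclotomic character. Frobenius elements are arithmetic. Throughout the paper we fix a modular representation $\rb:G_\Q\to GL_2(k)$ such that:
\begin{enumerate}
\item $\det\rb=\varepsilon\bmod p$, and the image of $\rb$ contains $SL_2(k)$;
\item $\rb$ is finite flat at $p$, and inertia at every $\ell\neq p$ acts unipotently.
\end{enumerate}
For example, one may take the $p$-torsion of a semistable elliptic curve over $\Q$, for any prime $p\geq 11$ of good reduction. Let $N$ be the product of the primes $\ell\neq p$ at which $\rb$ ramifies, and let $K$ be the field cut out by $\rb$.

As in \cite{BD}, a prime $q\nmid Np$ is called \emph{admissible} if
\[q\not\equiv\pm1\pmod p,\qquad \tr\rb(\Frob_q)=\pm(q+1).\]
Admissible primes have positive density.

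\subsection{The distribution problem}

Let $Q$ be a finite set of admissible primes. Consider the newforms $f$ of weight $2$ and level $\Gamma_0(N\prod_{q\in Q}q)$, with coefficients in $\overline{\Z}_p$, whose residual representation is $\rb$. Such forms exist by the level raising theorems of Ribet \cite{Ri} and Diamond--Taylor \cite{DT}. Define $\T_Q$ to be the $W$-subalgebra of $\prod_f\overline{\Z}_p$ generated by the tuples $(a_\ell(f))_f$, for $\ell$ prime to $p$ and to the level. The rank of $\T_Q$ is the number of these newforms. The problem is to describe the distribution of the ring $\T_Q$ as $Q$ varies.

Earlier work on these rings constructs special sets $Q$. Ramakrishna's method \cite{Ra} gives sets with $\T_Q=W$; see also \cite{Kh}. Khare and Ramakrishna \cite{KR} obtain prescribed ramified discrete valuation rings. The lifting results behind these constructions have been widely extended, for instance in \cite{FKP} and \cite{NP}, and they remain existence theorems. For Eisenstein maximal ideals, the question of how the Hecke algebra varies with the level goes back to Mazur \cite{Ma}, and data and heuristics can be found in \cite{WWE}. To our knowledge no limiting law was known for $\T_Q$, even for its rank.

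\subsection{Complete intersections}

Let $\CI$ be the set of isomorphism classes of rings which are reduced, finite free over $W$, and complete intersections. For $A\in\CI$ let $d(A)$ be the index in $W$ of the discriminant ideal of $A$, and define
\[\mu(A)=\frac{c}{\#\Aut(A)\cdot d(A)}.\]
We will see that $\CI$ is countable and that $\mu$ is a probability measure on it. It is the limit, as $g\to\infty$, of the law of the quotient of $P_g$ by $g$ random elements.

This model follows the random presentations which Friedman--Washington \cite{FW} and Boston--Bush--Hajir \cite{BBH} used to explain and extend the heuristics of Cohen and Lenstra \cite{CL}. On discrete valuation rings, the weights $\mu(A)$ are proportional to those of Serre's mass formula \cite{Se}.

\subsection{Main result}

Let $\Phi$ be a real function of $Q$. Write $\E_{r,X}\Phi$ for its mean over the sets of $r$ admissible primes $\leq X$. We say that $\Phi$ has \emph{average} $a$ if
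\[\lim_{r\to\infty}\ \limsup_{X\to\infty}\ |\E_{r,X}\Phi-a|=0.\]
The \emph{density} of a property of $Q$ is the average of its indicator function. As in Gerth's work on $4$-ranks of class groups \cite{Ge}, the number of primes tends to infinity last. We obtain no law for a fixed $r$, nor for levels ordered by size.

We first compute all the moments of $\T_Q$.

\begin{thm}\label{mom}
For every finite ring $A$, the average of $\#\Sur(\T_Q,A)$ is $1$.
\end{thm}

From this we deduce the main result.

\begin{thm}\label{main}
For every $A\in\CI$, the sets $Q$ with $\T_Q\simeq A$ have density
\[\frac{1}{\#\Aut(A)\cdot d(A)}\prod_{i\geq1}(1-\kappa^{-i}).\]
More generally, for any subset $\mathcal A\subset\CI$, the sets $Q$ with $\T_Q\in\mathcal A$ have density $\mu(\mathcal A)$.
\end{thm}

\begin{coro}\label{cor}
The number of newforms of level $N\prod_{q\in Q}q$ lifting $\rb$ has a limiting probability distribution on the positive integers. It equals $1$, $2$, $3$ with respective densities
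\[c,\qquad \frac{c}{\kappa-1},\qquad \frac{c}{\kappa(\kappa-1)}.\]
The ring $\T_Q$ is a discrete valuation ring with density $\prod_{i\geq2}(1-\kappa^{-i})$.
\end{coro}

Here is the idea of the proof. The ring $\T_Q$ is a deformation ring with a Steinberg condition at each $q\in Q$. We count its points over $A$ by induction on the length of $A$. The lifts of a deformation $\rho'$ through a small extension are the solutions of a square linear system. We cannot control the diagonal of this system. Nor can we control its constant terms at the primes where $\rho'$ ramifies.

However, the Steinberg condition allows the monodromy to vanish, and the induction hypothesis implies that a typical $\rho'$ is unramified at a positive proportion of the primes of $Q$. These primes can be varied while $\rho'$ stays fixed. The off-diagonal coefficients which they contribute are enough to randomize all the equations.

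The use of reciprocity between two auxiliary primes, to get around an uncontrolled diagonal term, comes from Khare--Larsen--Ramakrishna \cite{KLR}. For class groups and Selmer groups in twist families, the layers beyond the first were treated by Smith \cite{Sm}, with a different method.

\subsection{Outline of the paper}

Section \ref{random} constructs the measure $\mu$ and shows that it is determined by its moments. Section \ref{def} identifies $\T_Q$ with a deformation ring and sets up the linear system. In section \ref{cheb} we prove a Chebotarev theorem for fields whose ramified primes are as large as the primes being counted. It is applied to the coefficients of the system in section \ref{link}. Theorem \ref{mom} is proved in section \ref{moments}, and Theorem \ref{main} in section \ref{end}.

\section{Random complete intersections}\label{random}

\subsection{The limiting measure}

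Let $\mathcal R_g=P_g/(f_1,\ldots,f_g)$, where the $f_i$ are independent and Haar distributed in the maximal ideal of $P_g$. Then $e(\mathcal R_g)$ is the corank of a uniform $g\times g$ matrix over $k$. We will also meet matrices whose diagonal is not random.

\begin{lemma}\label{matrix}
Consider an $n\times n$ matrix over $k$ with fixed diagonal and with independent uniform entries elsewhere. Its corank is at least $t$ with probability at most $c^{-1}\kappa^{-t(t-1)}$.
\end{lemma}

\begin{proof}
If the corank is at least $t$, let $i_1<\cdots<i_t$ be the first $t$ rows which lie in the span of the preceding rows. The rows before $i_s$ span a space of dimension $i_s-s$. Row $i_s$ is uniform in a set with $\kappa^{n-1}$ elements. So a given sequence of indices occurs with probability at most $\prod_s\kappa^{-(n-i_s)-(s-1)}$. The integers $n-i_s\geq0$ are strictly decreasing, and summing over them gives at most $\kappa^{-t(t-1)}\prod_{i=1}^t(1-\kappa^{-i})^{-1}$.
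\end{proof}

If $A=P_g/(f_1,\ldots,f_g)$ belongs to $\CI$, then the image of $\det(\partial f_i/\partial x_j)$ generates the different of $A$, by a theorem of Tate \cite[Appendix]{MR}. This ideal has index $d(A)$ in $A$.

\begin{lemma}\label{det}
Let $A\in\CI$ and put $A_n=A/\m^n$. For all large $n$ the following hold.
\begin{enumerate}
\item If $I_n$ is the kernel of a surjection $P_g\to A_n$, then $I_n/(\m I_n+\m^n)$ has dimension $g$.
\item If $R\in\CI$ and $R/\m^n\simeq A_n$, then $R\simeq A$.
\item $\#\Aut(A_n)=\#\Aut(A)\cdot d(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e=e(A)$ and fix generators $a_1,\ldots,a_e\in\m_A$ of $A$. After a change of variables, any surjection $P_g\to A$ sends $x_i$ to $a_i$ for $i\leq e$ and to $0$ for $i>e$. By the Artin--Rees lemma in $P_e$, its kernel $I$ therefore satisfies
\begin{equation}\label{AR}
I\cap\m^n\subset\m I
\end{equation}
for all $n$ beyond a bound which depends only on $A$.

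\textbf{(1)}. Lift the given map to a surjection $P_g\to A$, with kernel $I$. Then $I_n=I+\m^n$. By (\ref{AR}) the space in question is $I/\m I$. It has dimension $g$, because $I$ is generated by a regular sequence of length $g$.

\textbf{(2)}. We have $e(R)=e$, so $R=P_e/(f'_1,\ldots,f'_e)$. Lift $P_e\to R\to A_n$ to a surjection $P_e\to A$, $x\mapsto y$, with kernel $I$. Then $(f')+\m^n=I+\m^n$. Write $f'_i=f_i+h_i$ with $f_i\in I$ and $h_i\in\m^n$. By (\ref{AR}) the $f_i$ generate $I$.

Thus $f'(y)\equiv 0\bmod\m_A^n$, and the Jacobian determinant of $f'$ at $y$ is congruent modulo $\m_A^{n-1}$ to a generator of the different. For large $n$, Hensel's lemma gives $y'\equiv y\bmod p$ with $f'(y')=0$. The map $x\mapsto y'$ is again surjective, and its kernel $I'$ contains $(f')$. The ideals $I'+\m^n$ and $(f')+\m^n$ have the same colength, so they are equal. Now (\ref{AR}) and Nakayama's lemma give $I'=(f')$.

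\textbf{(3)}. Write $A=P_e/(f)$, with $x\mapsto a$. Let $Y_n$ be the set of $e$-tuples $y$ in $\m_A$ which generate $A$ and satisfy $f(y)\equiv0\bmod\m_A^n$. The automorphisms of $A_n$ are the classes of $Y_n$ modulo $\m_A^n$.

The $Y_n$ form a decreasing sequence of compact sets. Their intersection is the finite set $\{\alpha(a):\alpha\in\Aut(A)\}$. Near each of these points, $y\mapsto f(y)$ is a homeomorphism onto a neighbourhood of $0$ in $A^{\oplus e}$, and it divides Haar measure by $d(A)$. For large $n$ the volume of $Y_n$ is therefore $\#\Aut(A)\cdot d(A)$ times that of $(\m_A^n)^{\oplus e}$.
\end{proof}

In particular $\CI$ is countable.

\begin{prop}\label{model}
Almost surely $\mathcal R_g\in\CI$. The measure $\mu$ has total mass $1$, and $\Prob(\mathcal R_g\simeq A)\to\mu(A)$ for each $A\in\CI$. For every finite ring $B$ we have $\E\,\#\Sur(\mathcal R_g,B)\to1$.
\end{prop}

\begin{proof}
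Fix the images of the $f_i$ in $\m/(\m^2,p)$, and suppose that they have corank $e$. Acting by $GL_g(W)$ on variables and equations, we may assume that these images are $0,\ldots,0,x_{e+1},\ldots,x_g$. Then $P_g/(f_{e+1},\ldots,f_g)\simeq P_e$. Hence, conditionally on $e(\mathcal R_g)=e$, the ring $\mathcal R_g$ has the law $\mu_e$ of $P_e/(f_1,\ldots,f_e)$, with the $f_i$ independent and Haar distributed in $(\m^2,p)$. This law does not depend on $g$.

A non-maximal prime ideal of $P_e$ has measure zero. So $p,f_1,\ldots,f_e$ is almost surely a system of parameters, and then $P_e/(f)$ is a finite free complete intersection. In that case $P_e$ is finite free over $W[[y_1,\ldots,y_e]]$ through $y_i\mapsto f_i-f_i(0)$. Its discriminant $\Delta(y)$ is nonzero, as the fraction fields have characteristic zero. The discriminant of $P_e/(f)$ is $\Delta(-f(0))$. This is almost surely nonzero, because $f(0)$ is uniform in $(pW)^e$ and independent of $f-f(0)$.

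So each $\mu_e$ is a probability measure on $\CI$. The classical count of matrices of given rank shows that the law of $\mathcal R_g$ tends to
\begin{equation}\label{mixture}
\sum_{e\geq0}\frac{c\,\kappa^{-e^2}}{\prod_{i=1}^e(1-\kappa^{-i})^2}\ \mu_e.
\end{equation}
By Lemma \ref{matrix} this has total mass $1$.

A given surjection $P_g\to B$ kills all the $f_i$ with probability $(\#\m_B)^{-g}$. The number of surjections is asymptotic to $(\#\m_B)^g$. This proves the last assertion.

Finally take $B=A_n$ with $n$ large, and condition on the $f_i$ lying in the kernel $I_n$ of a given surjection. The map $\mathcal R_g/\m^n\to A_n$ is bijective exactly when the $f_i$ span $I_n/(\m I_n+\m^n)$. By Lemma \ref{det}(1) the probability of this tends to $c$. Thus $\Prob(\mathcal R_g/\m^n\simeq A_n)\to c/\#\Aut(A_n)$. Parts (2) and (3) of that lemma now identify (\ref{mixture}) with $\mu$.
\end{proof}

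\subsection{The moment problem}

A general theory of such moment problems is due to Sawin and Wood \cite{SW}. We have a tail bound at our disposal, so a direct M\"obius inversion suffices.

\begin{prop}\label{inversion}
Let $T_1,T_2,\ldots$ be random elements of $\CI$. Suppose that:
\begin{enumerate}
\item $\E\,\#\Sur(T_i,B)\to1$ for every finite ring $B$;
\item $\Prob(e(T_i)\geq t)\leq C\kappa^{-t^2+Ct}$ for all $t\geq0$, with $C$ independent of $i$ and $t$.
\end{enumerate}
Then the law of $T_i$ tends to $\mu$ in total variation.
\end{prop}

\begin{proof}
Fix $A\in\CI$ and a large $n$. For a ring $R$ and $\pi\in\Sur(R,A_n)$, put
\[h(\pi)=\dim_k\ \ker\pi/(\m\ker\pi+\m^n).\]
Then $\pi$ induces an isomorphism $R/\m^n\simeq A_n$ if and only if $h(\pi)=0$. Since $R$ is a quotient of $P_{e(R)}$, Lemma \ref{det}(1) gives $h(\pi)\leq e(R)$. For the same reason there are at most $(\#A_n)^{e(R)}$ maps $\pi$.

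Let $\binom hj_\kappa$ be the number of subspaces of codimension $j$ in $k^h$. Recall that
\begin{equation}\label{binomial}
\sum_j\kappa^{j(j-1)/2}\binom hj_\kappa z^j=\prod_{i=0}^{h-1}(1+\kappa^iz).
\end{equation}
Put $S_j(R)=\sum_\pi\binom{h(\pi)}j_\kappa$. Taking $z=-1$ we obtain
\begin{equation}\label{mobius}
\#\Aut(A_n)\cdot\mathbf 1_{R/\m^n\simeq A_n}=\sum_{j\geq0}(-1)^j\kappa^{j(j-1)/2}S_j(R).
\end{equation}
Moreover
\[S_j(R)=\sum_{B\to A_n}\frac{\#\Sur(R,B)}{\#\Aut(B\to A_n)}.\]
Here the sum is over the finitely many isomorphism classes of surjections $B\to A_n$ such that $\m_B^n=0$ and the kernel is isomorphic to $k^j$ as a $B$-module. By (1) and Proposition \ref{model}, the sequences $\E S_j(T_i)$ and $\E S_j(\mathcal R_i)$ have the same limit.

If (\ref{mobius}) is truncated at $j=J$, there is no error when $e(R)\leq J$. In general the error is $O((\#A_n)^{e(R)}\kappa^{e(R)^2/2})$, by (\ref{binomial}) with $z=1$. So the expected error tends to $0$ as $J\to\infty$, uniformly in $i$. This follows from (2) for $T_i$, and from Lemma \ref{matrix} for $\mathcal R_i$.

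Together with Lemma \ref{det}(2), this shows that $\Prob(T_i\simeq A)\to\mu(A)$. Since $\mu$ is a probability measure on a countable set, the convergence holds in total variation.
\end{proof}

\section{Deformation rings}\label{def}

\subsection{Local conditions}

All deformations of $\rb$ will have determinant $\varepsilon$. Let $V$ be the space of trace zero matrices over $k$, with the adjoint action of $\rb$. The trace form identifies its Tate dual with $V^*=V(1)$.

A deformation is \emph{minimal} at $p$ if it is finite flat. It is minimal at $\ell\mid N$ if inertia acts by upper unitriangular matrices in some basis. It is minimal at any other prime if it is unramified there.

Let $q$ be admissible. There is a unique unramified character $\chi_q:G_q\to\{\pm1\}$ with $\rb|G_q\simeq\chi_q\varepsilon\oplus\chi_q$. A deformation is \emph{Steinberg} at $q$ if its restriction to $G_q$ is conjugate to
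\[\begin{pmatrix}\chi_q\varepsilon&*\\0&\chi_q\end{pmatrix}.\]
The entry $*$ may vanish. A deformation unramified at $q$ is Steinberg at $q$ if and only if $\Frob_q$ has trace $\chi_q(\Frob_q)(q+1)$.

We have $V|G_q=k(1)\oplus k\oplus k(-1)$. Since $q^2\not\equiv1\bmod p$, it follows that
\[H^1(G_q,V)=H^1_{st}\oplus H^1_{ur},\]
where $H^1_{st}=H^1(G_q,k(1))$ and $H^1_{ur}=H^1(G_q,k)$ are lines. They are the tangent spaces of the Steinberg and unramified conditions.

A deformation has \emph{type $Q$} if it is Steinberg at the primes of $Q$ and minimal elsewhere. Let $R_Q$ be the universal deformation ring of type $Q$. Let $\Sel_Q\subset H^1(G_\Q,V)$ be its tangent space and let $\Sel_Q^*\subset H^1(G_\Q,V^*)$ be the dual Selmer group. We use the following standard facts; see \cite[Chapter 2]{DDT}, \cite{Ra}, \cite[\S1]{Ta} and \cite{Bo}.
\begin{enumerate}
\item[(a)] A local deformation which satisfies one of these conditions lifts, within that condition, through every surjection of finite rings.
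\item[(b)] $e(R_Q)=\dim\Sel_Q=\dim\Sel^*_Q$.
\item[(c)] $R_Q$ is topologically generated by traces. It is the quotient of $P_e$ by $e$ elements, where $e=e(R_Q)$.
\end{enumerate}
The next statement is well known; compare \cite{Kh}.

\begin{prop}\label{RT}
We have $R_Q\simeq\T_Q$, and this ring belongs to $\CI$.
\end{prop}

\begin{proof}
Consider the deformation ring with no condition at $Q$ and minimal conditions elsewhere. By the theorem of Wiles and Taylor--Wiles \cite{Wi,TW}, in the form of \cite[Theorem 3.42]{DDT}, it is finite free over $W$ and reduced. Its $\overline{\Z}_p$-points come from newforms of weight $2$, trivial character and level prime to $p$.

The ring $R_Q$ is a quotient of it. So $R_Q$ is finite over $W$ and $R_Q[1/p]$ is reduced. By (c), $R_Q$ is then a flat complete intersection, and hence it is reduced.

A newform whose representation is Steinberg at $q$ cannot have level prime to $q$, because $|a_q|\leq2\sqrt q<q+1$. Since the level equals the conductor, the $\overline{\Z}_p$-points of $R_Q$ are exactly the newforms used to define $\T_Q$. Both rings are generated by traces of Frobenius elements, and the result follows.
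\end{proof}

\subsection{Images of deformations}

We call a deformation over a finite ring $A$ \emph{full} if its traces generate $A$. Thus $\Sur(R_Q,A)$ is the set of full deformations of type $Q$ over $A$.

\begin{lemma}\label{disjoint}
Let $\psi_1,\ldots,\psi_a\in H^1(G_\Q,V)$ and $\eta_1,\ldots,\eta_b\in H^1(G_\Q,V^*)$ be two linearly independent families. Their restrictions define a surjection
\[G_K\longrightarrow V^a\times(V^*)^b.\]
For any deformation $\rho$ over a finite ring, the map $\ker\rho\to(V^*)^b$ is surjective.
\end{lemma}

\begin{proof}
The representation $V$ of $SL_2(k)$ is absolutely irreducible, and its traces generate $k$. So $V$ and $V^*$ are simple over $\F_p$, with endomorphism ring $k$. The image of $\rb$ contains a scalar $z\in\F_p^\times$ with $z^2\neq1$. It acts trivially on $V$ and by $z^2$ on $V^*$. Hence $V\not\simeq V^*$ and $H^1(\Gal(K/\Q),V^*)=0$. Also $H^1(\Gal(K/\Q),V)=0$, because $H^1(SL_2(k),V)=0$ for $p\geq7$ \cite[Lemma 2.48]{DDT}.

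If the image of $G_K$ were a proper submodule, a nontrivial linear combination of the $\psi_i$, or of the $\eta_i$, would vanish on $G_K$. This contradicts inflation--restriction.

The cokernel of the second map is an equivariant quotient of $\rho(G_K)$. Its composition factors therefore occur in $M_2(k)$, on which $z$ acts trivially. So the cokernel is zero.
\end{proof}

The following lemma is a variant of a result of Boston \cite{Bos}.

\begin{lemma}\label{image}
The image of a full deformation $\rho$ over $A$ contains $SL_2(A)$.
\end{lemma}

\begin{proof}
Let $H\subset SL_2(A)$ be the commutator subgroup of the image. It maps onto $SL_2(k)$. Suppose first that $\m^2=0$. Then $H\cap(V\otimes_k\m)=V\otimes_k\mathfrak a$ for a subspace $\mathfrak a\subset\m$. If $\mathfrak a\neq\m$, divide by a hyperplane containing $\mathfrak a$. We are reduced to the case where $H\simeq SL_2(k)$ and $A$ is $W/p^2$ or $k[x]/x^2$.

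The first case is impossible, because a nontrivial unipotent matrix has no lift of order $p$ to $W/p^2$. In the second case $\rho(G_K)$ is a submodule of $V$. It is generated by its commutators with the image, so it lies in $H\cap V=0$. By Lemma \ref{disjoint} the deformation is trivial, which contradicts fullness.

For general $A$, we have shown that $H$ maps onto $SL_2(A/\m^2)$. Since $[V,V]=V$, taking commutators shows by induction that $H$ fills every graded piece $V\otimes\m^i/\m^{i+1}$ of the congruence filtration.
\end{proof}

\subsection{The linear system}\label{system}

By Ramakrishna's argument there is a finite set $Q_0$ of admissible primes with $\Sel_{Q_0}=\Sel^*_{Q_0}=0$. Indeed, given nonzero $\psi\in\Sel_Q$ and $\eta\in\Sel^*_Q$, Lemma \ref{disjoint} provides an admissible $q\notin Q$ at which both are locally nonzero. Pairing with $\eta$ shows that every class in $\Sel_{Q\cup\{q\}}$ is unramified at $q$. So this group is contained in $\Sel_Q$, and it does not contain $\psi$.

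We fix $Q_0$ from now on. It serves only to provide coordinates. Let $\mathcal B_w\subset H^1(G_w,V)$ be the local conditions which define $\Sel_{Q_0}$.

For each admissible $v$ we define a nonzero functional $\lambda_v$ on $H^1(G_v,V)$. If $v\in Q_0$, we choose one with kernel $H^1_{ur}$. If $v\notin Q_0$, we put
\[\lambda_v(\psi)=\tr\big(\psi(\Frob_v)\rb(\Frob_v)\big),\]
which has kernel $H^1_{st}$. In both cases $\lambda_v$ is nonzero on the line $\mathcal B_v$.

By Poitou--Tate duality there is a class $\psi_v\in H^1(G_\Q,V)$ which lies in $\mathcal B_w$ for all $w\neq v$, but not in $\mathcal B_v$. It is unique up to a scalar. In the same way there is $\eta_v\in H^1(G_\Q,V^*)$ which lies in $\mathcal B_w^\perp$ for all $w\neq v$, but not in $\mathcal B_v^\perp$. We scale $\eta_v$ so that the local pairing $\langle\,\cdot\,,\eta_v\rangle_v$ agrees with $\lambda_v$ on $\mathcal B_v$. For distinct admissible primes $q,v$, global reciprocity gives
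\begin{equation}\label{rec}
\lambda_v(\psi_q)=-\langle\psi_q,\eta_v\rangle_q.
\end{equation}

Let $Q$ be disjoint from $Q_0$. Let $H(Q)\subset H^1(G_\Q,V)$ be the space of classes which satisfy the minimal tangent conditions outside $Q_0\cup Q$. The $\psi_v$ with $v\in Q_0\cup Q$ form a basis of $H(Q)$. Hence $\Sel_Q$ is the kernel of the square matrix
\begin{equation}\label{J}
\big(\lambda_v(\psi_w)\big)_{v,w\in Q_0\cup Q}.
\end{equation}

Let $A\to A'$ be a surjection of finite rings whose kernel has length one, and identify the kernel with $k$.

\begin{lemma}\label{lifts}
Let $Y$ be a finite set of admissible primes disjoint from $Q_0$, and let $\rho'$ be a deformation of type $Y$ over $A'$. Then $\rho'$ has a lift $\tilde\rho$ to $A$ which is minimal outside $Q_0\cup Y$.

Suppose that $\rho'$ also has type $Q$, where $Q\supset Y$ is disjoint from $Q_0$. Then $\psi\mapsto(1+\psi)\tilde\rho$ is a bijection from the solutions $\psi\in H(Q)$ of
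\begin{equation}\label{eqs}
\delta_v+\lambda_v(\psi)=0\qquad(v\in Q_0\cup Q)
\end{equation}
to the deformations of type $Q$ lifting $\rho'$. Here $\delta_v\in k$ depends only on $v$ and on $\tilde\rho|G_v$.
\end{lemma}

\begin{proof}
Local lifts exist by (a). By Poitou--Tate duality, the obstruction to the existence of $\tilde\rho$ lies in the dual of the dual Selmer group of $H(Y)$. That Selmer group is contained in $\Sel^*_{Q_0}=0$.

The automorphisms of $\rho'$ are scalars. So the lifts which are minimal outside $Q_0\cup Q$ form a torsor under $H(Q)$. For $v\in Q_0\cup Q$ choose a lift of $\rho'|G_v$ which is unramified if $v\in Q_0$ and Steinberg if $v\in Q$. It differs from $\tilde\rho|G_v$ by a class in $H^1(G_v,V)$. Let $\delta_v$ be the image of this class under $\lambda_v$. Since $\ker\lambda_v$ is the tangent space of the required condition, $\delta_v$ is independent of the choice, and the condition at $v$ is (\ref{eqs}).
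\end{proof}

\section{Frobenius elements in varying fields}\label{cheb}

Let
\[\Sigma=\{\pm\mathrm{diag}(a,1):a\in\F_p^\times,\ a\neq\pm1\}\subset\rb(G_\Q)=\Gal(K/\Q).\]
The Frobenius class of an admissible prime $q$ contains exactly one $\sigma\in\Sigma$. A \emph{marking} of $q$ is a prime of $K$ above $q$ with Frobenius $\sigma$. Let $F_\sigma$ be the fixed field of $\sigma$. The marked primes with Frobenius $\sigma$ correspond bijectively to the primes of $F_\sigma$ of degree one, not dividing $Np$, whose Frobenius in $K/F_\sigma$ is $\sigma$.

We need the Chebotarev theorem up to $X$ in fields whose discriminant is a large power of $X$. The next proposition provides it after a few primes have been excluded. It is a mean value argument in the manner of \cite{DK}; see \cite{PTW} for related results in families of number fields.

\begin{prop}\label{chebotarev}
Fix integers $r$ and $D$. For large $X$ there is a set $\mathcal E_X$ of at most $X^{1/2}$ primes with the following property. Let $L\supset K$ be Galois over $\Q$, with $[L:K]$ a power of $p$ not exceeding $D$. Suppose that $L$ is unramified outside $Np$, $Q_0$, and at most $r$ further primes $\leq X$, none of which is in $\mathcal E_X$.

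Then, for each $\sigma\in\Sigma$, the Frobenius classes in $\Gal(L/F_\sigma)$ of the marked primes $q\leq X$ with Frobenius $\sigma$ are equidistributed in the coset above $\sigma$. The error tends to $0$ as $X\to\infty$, uniformly in $L$.
\end{prop}

\begin{proof}
Fix $\sigma$ and put $F=F_\sigma$. Consider all the fields $L$ as in the statement, for the moment without excluding any prime. Let $\mathcal X$ be the set of nontrivial irreducible characters of $G_F$ which factor through one of the groups $\Gal(L/F)$. The fields $L$ have bounded degree and discriminant $X^{O(1)}$.

For two such fields, $\Gal(LL'/F)$ is an extension of a cyclic group of order dividing $p-1$ by a $p$-group. It is therefore supersolvable, and its irreducible representations are monomial. If $\chi\neq\chi'$ are in $\mathcal X$, it follows that $L(s,\chi\otimes\overline{\chi'})$ is a product of boundedly many $L$-functions of nontrivial Hecke characters. So it is entire. The convexity bound \cite[Chapter 5]{IK} gives
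\begin{equation}\label{convex}
L(s,\chi\otimes\overline{\chi'})\ll\big(X(1+|s|)\big)^{C}\qquad(3/4\leq\mathrm{Re}\,s\leq2),
\end{equation}
with $C$ independent of $X$, $\chi$ and $\chi'$.

Put $a_\chi(\mathfrak p)=\chi(\Frob_{\mathfrak p})$ if $\chi$ is unramified at $\mathfrak p$, and $a_\chi(\mathfrak p)=0$ otherwise. Extend $a_\chi$ multiplicatively to squarefree ideals, and by zero to the others. The series $\sum a_\chi(\mathfrak n)\overline{a_{\chi'}(\mathfrak n)}\,\mathrm N\mathfrak n^{-s}$ is $L(s,\chi\otimes\overline{\chi'})$ times an Euler product. This product is holomorphic and uniformly bounded on $\mathrm{Re}\,s\geq3/4$, since the number of ramified primes is bounded. Mellin inversion and (\ref{convex}) give, for $Z\geq 2$,
\begin{equation}\label{orth}
\sum_{\mathfrak n}a_\chi(\mathfrak n)\overline{a_{\chi'}(\mathfrak n)}\exp(-\mathrm N\mathfrak n/Z)\ll Z^{3/4}X^C\qquad(\chi\neq\chi').
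\end{equation}
For $\chi=\chi'$, comparison with a divisor function bounds the same sum by $Z(\log Z)^{O(1)}$.

Fix $\delta>0$. Call $\chi\in\mathcal X$ \emph{bad} if
\[\Big|\sum_{\mathrm N\mathfrak p\leq X}a_\chi(\mathfrak p)\Big|>\delta\pi(X),\]
and let $B$ be the number of bad characters. Fix an integer $m>4C$, and put $Z=X^m$. Let $\mathcal N$ be the set of products of $m$ distinct primes of $F$ of norm $\leq X$. Then
\[\sum_{\mathfrak n\in\mathcal N}a_\chi(\mathfrak n)=\frac1{m!}\Big(\sum_{\mathrm N\mathfrak p\leq X}a_\chi(\mathfrak p)\Big)^m+O(\pi(X)^{m-1}).\]
For bad $\chi$ this has absolute value $\gg\pi(X)^m$. Choose $u_\chi$ of modulus one so that its product with this sum is positive. By the Cauchy--Schwarz inequality and (\ref{orth}),
\begin{align*}
B^2\pi(X)^{2m}&\ll\#\mathcal N\sum_{\mathfrak n}\Big|\sum_{\chi\ \mathrm{bad}}u_\chi a_\chi(\mathfrak n)\Big|^2\exp(-\mathrm N\mathfrak n/Z)\\
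&\ll\pi(X)^m\big(BX^m(\log X)^{O(1)}+B^2X^{3m/4+C}\big).
\end{align*}
The last term is negligible compared with the left side. Hence $B\ll(\log X)^{O(1)}$.

Let $\mathcal E_X$ consist of the rational primes, outside $Np$ and $Q_0$, above which some bad character ramifies. It has at most $(\log X)^{O(1)}$ elements. By Hermite's theorem, the characters in $\mathcal X$ which are unramified outside $Np$ and $Q_0$ lie in a finite set independent of $X$. By the usual Chebotarev theorem none of them is bad when $X$ is large. So if $L$ is unramified at $\mathcal E_X$, no character of $\Gal(L/F)$ is bad.

The primes of degree greater than one are negligible, so orthogonality of characters gives equidistribution with error $O(\delta)$. To finish, take the union of the exceptional sets over $\sigma$, and let $\delta$ tend to $0$ slowly enough with $X$.
\end{proof}

\section{Linking numbers}\label{link}

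We call the entries $\lambda_v(\psi_w)$ of (\ref{J}) with $v\neq w$ \emph{linking numbers}. In this section we prove that they are equidistributed.

A \emph{random prime} will be an admissible $q\leq X$, chosen uniformly, together with a marking, chosen uniformly. We fix $r\geq2$ and a bound for the orders of the finite rings under consideration. We apply Proposition \ref{chebotarev} with $D$ large in terms of these data. The symbol $o(1)$ refers to $X\to\infty$.

The marking allows us to normalize $\psi_q$ for $q\notin Q_0$. Take $\Frob_q$ above the marking, so that $\rb(\Frob_q)\in\Sigma$. The coinvariants of $\Frob_q$ on $V^*$ form a line, with the lower left matrix entry as coordinate. Since $\psi_q$ is ramified at $q$, we can scale it so that
\[-\langle\psi_q,\eta\rangle_q=\eta(\Frob_q)_{21}\]
for every class $\eta$ unramified at $q$. The right side depends only on the class $\eta$ and the marking. Formula (\ref{rec}) becomes
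\begin{equation}\label{rec2}
\lambda_v(\psi_q)=\eta_v(\Frob_q)_{21}\qquad(v\neq q).
\end{equation}

\begin{lemma}\label{one}
Let $Y$ be a set of at most $r$ admissible primes $\leq X$, each with a marking, disjoint from $Q_0\cup\mathcal E_X$. Let $q$ be a random prime. The following hold with an error $o(1)$, uniformly in $Y$ and $\rho$.
\begin{enumerate}
\item The vector $\big(\lambda_q(\psi_v),\lambda_v(\psi_q)\big)_{v\in Y}$ is uniformly distributed.
\item Let $\rho$ be a full deformation of type $Y$ over $A$. Then $\rho$ is Steinberg at $q$ with probability $1/\#\m_A$. Conditionally on this event, the vector $(\lambda_v(\psi_q))_{v\in Q_0\cup Y}$ is uniformly distributed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the extension of $K$ cut out by the classes $\psi_v$ and $\eta_v$ with $v\in Q_0\cup Y$, and also by $\rho$ in case (2). It is Galois over $\Q$, and it is a $p$-extension of $K$ of bounded degree. Fix $\sigma=\rb(\Frob_q)$. By (\ref{rec2}), all the quantities in the statement are functions of the class of $\Frob_q$ in $\Gal(L/F_\sigma)$. By Proposition \ref{chebotarev} we may replace $\Frob_q$ by $\gamma\tilde\sigma$, where $\tilde\sigma$ is a fixed lift of $\sigma$ and $\gamma$ is uniform in $\Gal(L/K)$.

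Each of our cocycles satisfies $\psi(\gamma\tilde\sigma)=\psi(\gamma)+\psi(\tilde\sigma)$. So (1) follows from the first assertion of Lemma \ref{disjoint}. Its second assertion shows that the $\eta_v(\gamma\tilde\sigma)$ are jointly uniform and independent of $\rho(\gamma\tilde\sigma)$.

It remains to compute the probability in (2). Condition on the determinant $d$ of $\rho(\gamma\tilde\sigma)$. By Lemma \ref{image}, this element is then uniform among the lifts $\left(\begin{smallmatrix}x&y\\z&w\end{smallmatrix}\right)$ of $\sigma$ with determinant $d$. For fixed $y$ and $z$, the trace is $x+(d+yz)/x$. Its derivative in $x$ is a unit, because $\sigma$ has distinct eigenvalues. So the trace is uniform in its class modulo $\m_A$. The Steinberg condition prescribes one value in this class, namely $\pm(d+1)$.
\end{proof}

The next lemma is the reason why we need no information on the diagonal entries $\lambda_q(\psi_q)$.

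\begin{lemma}\label{many}
Let $q_1,\ldots,q_u$ be independent random primes, with $u\leq r$. Let $\varphi$ be any function from marked primes to a fixed finite set; it may depend on $X$. Then the linking numbers $\lambda_{q_i}(\psi_{q_j})$, $i\neq j$, are jointly uniform and independent of $(\varphi(q_i))_i$. This holds with an error $o(1)$, uniformly in $\varphi$.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, any fixed number of random primes are distinct and lie outside $Q_0\cup\mathcal E_X$. We ignore the complementary event.

Let $\omega$ be a nontrivial additive character of $k^2$, and put
\[\Omega(q,q')=\omega\big(\lambda_{q'}(\psi_q),\lambda_q(\psi_{q'})\big).\]
For functions $\alpha,\beta$ bounded by $1$, the Cauchy--Schwarz inequality gives
\[\big|\E_{q,q'}\,\alpha(q)\beta(q')\Omega(q,q')\big|^2\leq\E_{v,w}\big|\E_{q'}\,\Omega(v,q')\overline{\Omega(w,q')}\big|.\]
The right side is $o(1)$, by Lemma \ref{one}(1) with $Y=\{v,w\}$.

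Now take a nontrivial character of $k^{u(u-1)}$, evaluate it on the linking numbers, and multiply by the indicator function of a given value of $(\varphi(q_i))_i$. The character is nontrivial on the two coordinates attached to some pair $\{i,j\}$. When the other primes are fixed, our product has the form $\alpha(q_i)\beta(q_j)\Omega(q_i,q_j)$. Its expectation is therefore $o(1)$. The lemma follows by Fourier inversion.
\end{proof}

From now on $Q=\{q_1,\ldots,q_r\}$ consists of independent random primes. We always have $e(R_Q)\leq e(R_\emptyset)+r$. So for fixed $r$ the quantities we count are bounded independently of $X$. Their expectations therefore agree with $\E_{r,X}$ up to $o(1)$, and we may assume that the $q_i$ are distinct and outside $Q_0\cup\mathcal E_X$.

\begin{prop}\label{tail}
For all $r$ and $t\geq0$,
\[\limsup_{X\to\infty}\ \Prob\big(e(R_Q)\geq t+\#Q_0\big)\leq c^{-1}\kappa^{-t(t-1)}.\]
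\end{prop}

\begin{proof}
The corank of (\ref{J}) exceeds that of its $Q\times Q$ block by at most $\#Q_0$. Apply Lemma \ref{many} with $\varphi(q)=\lambda_q(\psi_q)$, and then Lemma \ref{matrix}.
\end{proof}

\section{Computation of the moments}\label{moments}

Put $M_r(A)=\E\,\#\Sur(R_Q,A)$. We call a function of $r$ and $X$ \emph{negligible} if the upper limit of its absolute value, as $X\to\infty$, tends to $0$ as $r\to\infty$. By Proposition \ref{RT}, Theorem \ref{mom} says that $M_r(A)-1$ is negligible.

We argue by induction on the length of $A$, the case $A=k$ being trivial. Fix a surjection $A\to A'$ whose kernel has length one, and assume that $M_r(A')-1$ is negligible. Put $\theta=1/\#\m_{A'}$.

For $\rho'\in\Sur(R_Q,A')$, let $U(\rho')$ be the set of indices $i$ such that $\rho'$ is unramified at $q_i$. Put $Y(\rho')=\{q_i:i\notin U(\rho')\}$. We call $\rho'$ \emph{typical} if
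\[\#U(\rho')\geq\theta r/2\qquad\text{and}\qquad\dim\Sel_{Y(\rho')}\leq\theta r/4.\]

\begin{lemma}\label{atypical}
The expected number of atypical elements of $\Sur(R_Q,A')$ is negligible. So is the expected number of their lifts to $A$ of type $Q$.
\end{lemma}

\begin{proof}
Fix a set $U_0$ of $j$ indices. The elements $\rho'$ with $U_0\subset U(\rho')$ are the full deformations of type $\{q_i:i\notin U_0\}$ which are Steinberg at the other $j$ primes. By Lemma \ref{one}(2) their expected number is $\theta^jM_{r-j}(A')+o(1)$. We use this for $j=0,1,2$. The induction hypothesis then shows that
\[\E\sum_{\rho'}\Big(\frac{\#U(\rho')}r-\theta\Big)^2\]
is negligible. So the expected number of $\rho'$ with $\#U(\rho')<\theta r/2$ is negligible.

Apply Proposition \ref{tail} to each of the $2^r$ subsets of indices. The probability that some $Y\subset Q$ has $\dim\Sel_Y>\theta r/4$ is at most $\kappa^{-\theta^2r^2/16+O(r)}+o(1)$. The total number of $\rho'$ is at most $\kappa^{O(r)}$. This proves the first assertion.

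Let $Z$ be the number of atypical $\rho'$, and put $e=e(R_Q)$. Then $Z\leq(\#A')^e$, and each $\rho'$ has at most $\kappa^e$ lifts. By the Cauchy--Schwarz inequality,
\[\E(Z\kappa^e)\leq(\E Z)^{1/2}\,\E\big((\#A')^e\kappa^{2e}\big)^{1/2}.\]
By Proposition \ref{tail}, the upper limit in $X$ of the second factor is bounded independently of $r$.
\end{proof}

We now fix a set $U$ of $u\geq 1$ indices and the primes $Y=\{q_i:i\notin U\}$. We also fix a full deformation $\rho'$ of type $Y$ over $A'$. Only the primes $q_i$ with $i\in U$ remain random. Let $\mathcal S$ be the event that $\rho'$ is Steinberg at all of them. It has probability $\theta^u+o(1)$.

\begin{lemma}\label{typical}
Conditionally on $\mathcal S$, the expected number of full lifts of $\rho'$ to $A$ of type $Q$ differs from $1$ by at most
\[\big(2u\kappa^2+\#\Sel_Y\big)\kappa^{-u}+o(1).\]
The term $o(1)$ is uniform in $Y$ and $\rho'$.
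\end{lemma}

\begin{proof}
Choose $\tilde\rho$ as in Lemma \ref{lifts}. It does not depend on the random primes. An element of $H(Q)$ is uniquely of the form $\psi+\sum_{j\in U}b_j\psi_{q_j}$, with $\psi\in H(Y)$ and $b\in k^U$. Put $n=\#Q_0+\#Y=\dim H(Y)$. The system (\ref{eqs}) consists of the $n$ equations
\begin{equation}\label{old}
\delta_v+\lambda_v(\psi)+\sum_{j\in U}b_j\lambda_v(\psi_{q_j})=0\qquad(v\in Q_0\cup Y)
\end{equation}
and the $u$ equations
\begin{equation}\label{new}
\delta_{q_i}+\lambda_{q_i}(\psi)+b_i\lambda_{q_i}(\psi_{q_i})+\sum_{j\in U\setminus\{i\}}b_j\lambda_{q_i}(\psi_{q_j})=0\qquad(i\in U).
\end{equation}

A solution with $b\neq0$ gives a full lift. Indeed, a lift which is not full is defined over a subring of $A$ that maps isomorphically to $A'$. So it has the same kernel as $\rho'$. But if $b_j\neq0$, the lift ramifies at $q_j$, and $\rho'$ does not.

Fix $(\psi,b)$. We apply Lemma \ref{many} to the following function $\varphi(q)$. It records whether $\rho'$ is Steinberg at $q$ and, if so, the values
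\[\delta_q+\lambda_q(\psi),\qquad\lambda_q(\psi_q),\qquad(\lambda_v(\psi_q))_{v\in Q_0\cup Y}.\]
The $\varphi(q_i)$ determine the event $\mathcal S$, the equations (\ref{old}), and the first three terms of (\ref{new}). All probabilities below are conditional on $\mathcal S$, and are computed up to $o(1)$.

If $b\neq0$, then (\ref{old}) holds with probability $\kappa^{-n}$. This follows from Lemma \ref{one}(2), applied to a prime $q_j$ with $b_j\neq0$. There are three cases.

\emph{The vector $b$ has at least two nonzero coordinates.} In each equation (\ref{new}), some linking number occurs with a nonzero coefficient in the last sum. Different equations involve different linking numbers. By Lemma \ref{many}, these $u$ equations hold with probability $\kappa^{-u}$, independently of (\ref{old}). So $(\psi,b)$ is a solution with probability $\kappa^{-n-u}$. The total contribution of this case is
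\[1-\big(1+u(\kappa-1)\big)\kappa^{-u}.\]

\emph{The vector $b$ has exactly one nonzero coordinate $b_j$.} The same argument applies to the $u-1$ equations (\ref{new}) with $i\neq j$. The total contribution is at most $u(\kappa-1)\kappa^{1-u}$.

\emph{The vector $b$ is zero.} The solutions of (\ref{old}) are the lifts of $\rho'$ of type $Y$, and there are at most $\#\Sel_Y$ of them. By Lemma \ref{one}(2), a full one is Steinberg at all the $q_i$, $i\in U$, with conditional probability $(\#\m_{A'}/\#\m_A)^u=\kappa^{-u}$. The total contribution is at most $\#\Sel_Y\cdot\kappa^{-u}$.

Adding the three contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mom}]
The elements $\rho'\in\Sur(R_Q,A')$ with $U(\rho')=U$ are the full deformations of type $Y$ which ramify at every prime of $Y$ and for which $\mathcal S$ holds. Whether such a $\rho'$ is typical depends only on $U$ and $Y$. For typical $\rho'$, the bound of Lemma \ref{typical} is at most
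\[2r\kappa^{2-\theta r/2}+\kappa^{-\theta r/4}+o(1),\]
which is negligible.

Multiply by $\Prob(\mathcal S)$, sum over $\rho'$, average over $Y$, and sum over $U$. We find that the expected number of typical $\rho'$ and the expected number of their full lifts of type $Q$ differ by a negligible amount. By Lemma \ref{atypical}, $M_r(A)-M_r(A')$ is negligible. This completes the induction.
\end{proof}

\section{Distribution of Hecke algebras}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the statement fails for some $\mathcal A\subset\CI$. Then there are $\delta>0$ and a sequence $r_i\to\infty$ with the following property. For each $i$ there are arbitrarily large $X$ for which the proportion of sets $Q$ of $r_i$ admissible primes $\leq X$ with $\T_Q\in\mathcal A$ differs from $\mu(\mathcal A)$ by more than $\delta$.

Choose such a value $X_i$, and let $T_i$ be the corresponding random ring. It lies in $\CI$ by Proposition \ref{RT}. There are only countably many finite rings. So Theorem \ref{mom} gives condition (1) of Proposition \ref{inversion}, provided that the $X_i$ grow fast enough. For fixed $r_i$, the integer $e(\T_Q)$ takes only finitely many values. So Proposition \ref{tail} gives condition (2) when the $X_i$ are large enough. The law of $T_i$ then tends to $\mu$ in total variation, which is a contradiction.
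\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The number of newforms is the rank of $\T_Q$, so the first assertion follows from Theorem \ref{main}. To compute the densities we use (\ref{mixture}).

The case $e=0$ has mass $c$ and gives the ring $W$. A ring in $\CI$ with $e\geq2$ has rank at least $4$, and it is not a discrete valuation ring. The case $e=1$ has mass $c\kappa^{-1}(1-\kappa^{-1})^{-2}$. It gives the ring $W[[x]]/(f)$, with $f$ Haar distributed in $(p,x^2)$. This ring has rank $n\geq2$ with probability $\kappa^{2-n}(1-\kappa^{-1})$. It is a discrete valuation ring exactly when $f(0)\notin p^2W$, which has probability $1-\kappa^{-1}$. The stated values follow.
\end{proof}

\noindent\textbf{Remark.} Let $E$ be a finite totally ramified extension of $W[1/p]$, with discriminant $p^aW$ and with $w$ automorphisms over $W[1/p]$. Theorem \ref{main} says that $\T_Q$ is isomorphic to the ring of integers of $E$ with density $c/(w\kappa^a)$. For our $\rb$, this is a quantitative form of the existence theorem of Khare and Ramakrishna \cite{KR}.

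\end{document}
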